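\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Id}{{\rm Id}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Stress regularity for isotropic yield criteria]{Stress regularity in quasi-static perfect plasticity with an arbitrary isotropic yield criterion}
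\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Perfect plasticity, Quasi-static evolution, Regularity, Isotropy, Tresca criterion, Mohr-Coulomb criterion, Drucker-Prager criterion}

\begin{abstract}
We prove that, in dimensions two and three, the stress of a quasi-static elastic--perfectly plastic evolution has locally square integrable spatial derivatives for every isotropic convex elasticity set. No smoothness, curvature or boundedness of the yield surface is required. In particular, the result applies to the three-dimensional Tresca, Mohr-Coulomb, Drucker-Prager and Rankine criteria. For the Tresca, Drucker-Prager and Rankine criteria it holds in every dimension and for all values of the parameters. An example with smooth data shows that, without isotropy, the stress may jump across a hyperplane.
\end{abstract}

\maketitle

\section{Introduction}

In a perfectly plastic solid the stress can never leave a fixed convex set. The response is elastic in the interior of this set, and the material can flow, without hardening, once its boundary is reached.\medskip

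Let $\Om\subset\R^n$ be the region occupied by the body. For small strains and slow loading, the displacement $u$, the stress $\sigma$ and the plastic strain $p$ solve
\begin{equation}\label{eq:model}
-\Div\sigma=f,\qquad Eu=\A\sigma+p,\qquad \sigma\in K,\qquad \dot p\in N_K(\sigma)
\end{equation}
in $\Om\times(0,T)$. Here $f$ is the body load, $Eu$ the symmetric gradient of $u$, $\A$ the inverse of the elasticity tensor, $K$ the elasticity set, and $N_K(\sigma)$ the normal cone to $K$ at $\sigma$.

The set $K$ is \emph{isotropic} if membership in $K$ depends only on the principal stresses $\tau_1\geq\dots\geq\tau_n$. Writing $\tau_D$ for the deviatoric part of $\tau$, the classical examples are
\[
\begin{array}{ll}
|\tau_D|\leq\kappa & \text{(Von Mises)},\\
\tau_1-\tau_n\leq\kappa & \text{(Tresca)},\\
|\tau_D|+\alpha\tr\tau\leq\kappa & \text{(Drucker-Prager)},\\
\tau_1-\tau_n+\alpha(\tau_1+\tau_n)\leq\kappa & \text{(Mohr-Coulomb, $\alpha<1$)},\\
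\tau_1\leq\kappa & \text{(Rankine)},
\end{array}
\]
with $\alpha,\kappa>0$. The first two model metals, and the others model soils, rocks and masonry.\medskip

The plastic strain in \eqref{eq:model} is in general only a measure, and the displacement may be discontinuous (see \cite{Suquet,T,DMDSM}). For the stress one expects more, namely
\begin{equation}\label{eq:goal}
\sigma\in L^\infty(0,T;H^1_\loc(\Om)).
\end{equation}
For the Von Mises criterion, Sobolev regularity is due to Seregin \cite{S1} in the static case, and to Bensoussan and Frehse \cite{BF} and Demyanov \cite{Dem} in the quasi-static case (see also \cite{Lo,BuF}). Babadjian, Giacomini and Mora \cite{BGM} extended it to the sets $K=K_D+\R\,\Id$, where $K_D$ is a compact convex set of deviatoric matrices with $C^2$ boundary and positive definite second fundamental form. This excludes the Tresca criterion, which is left as an open question in \cite{BGM}. For pressure dependent criteria, Babadjian and Mora \cite{BM}, building on the static result of Seregin \cite{Se}, proved \eqref{eq:goal} for the Drucker-Prager cone when $n=2$, $\alpha\neq1/\sqrt2$, and the elasticity tensor is isotropic.\medskip

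We show that in the physical dimensions $n=2,3$, property \eqref{eq:goal} holds for \emph{every} isotropic convex set $K$ and every elasticity tensor (Theorem~\ref{thm:main}). This answers the question on the Tresca criterion in the quasi-static setting, and covers the three-dimensional Mohr-Coulomb pyramid. We also prove \eqref{eq:goal} in every dimension for the Tresca and Rankine criteria, and for the Drucker-Prager criterion with any $\alpha>0$. Thus all three restrictions in \cite{BM} are removed. On the other hand, \eqref{eq:goal} is false for general convex sets, already in the plane and for smooth data (Theorem~\ref{thm:counter}). We do not know whether it holds for all isotropic sets when $n\geq4$.\medskip

Let us describe the argument, assuming for a moment that $f=0$ and that the solution is smooth. Set $v=\dot u$ and $q=\dot p$, and let $\varphi$ be a cut-off function. As in the papers quoted above, one differentiates the equilibrium equation and tests it with $\varphi\,\partial_kv$. This gives
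\begin{multline}\label{eq:formal}
\int\varphi\,\A\partial_k\dot\sigma:\partial_k\sigma+\int\varphi\,\partial_k\sigma:\partial_kq\\
=-2\int\partial_i\varphi\,(\partial_k\sigma\,Ev)_{ik}+\int(\sigma:D^2\varphi)\Div v+\int\sigma_{ij}v_k\,\partial_{ijk}\varphi .
\end{multline}
Since $q$ is bounded only in $L^1$, the product $\partial_k\sigma\,q$ has to be absorbed by $\partial_k\sigma:\partial_kq$. Earlier proofs do this by estimating $|\nabla\sigma_D||q|$ through the curvature of $\partial K$, which is impossible on a flat face. Our starting point is that, because $\Div\sigma=0$, only a commutator appears in \eqref{eq:formal}:
\[
(\partial_k\sigma\,q)_{ik}=(\partial_k\sigma\,q-q\,\partial_k\sigma)_{ik}.
\]
This commutator only detects the rotation of the principal axes, and along rotations every isotropic yield surface is curved. Formally,
\[
\sum_k|\partial_k\sigma\,q-q\,\partial_k\sigma|^2\leq C\,(\sigma_D:q_D)\,(\partial_k\sigma:\partial_kq).
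\]
This is enough when the deviatoric stress is bounded.

For pressure dependent criteria one must still control integrals of the type $\int\sigma\Div v$. In the plane this follows from the embedding of $BD$ into $L^2$, which fails for $n\geq3$. In dimension three we prove instead that $v$ is square integrable \emph{on the set where the stress is large}. At a point of that set the flow rule forces $v$ to be almost monotone along an open cone of directions, and the error is controlled by a nonlocal version of \eqref{eq:formal}. The same nonlocal estimate treats the Drucker-Prager cone in higher dimensions. It also spares us any chain rule, and any preliminary regularity of the approximate solutions.\medskip

Section~\ref{sec:2} contains the setting and the statements. Section~\ref{sec:3} recalls the Perzyna approximation, which was used for regularity purposes in \cite{Lo,BM}. In Section~\ref{sec:4} we derive the algebraic consequences of isotropy, and in Section~\ref{sec:5} the nonlocal estimate. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:6}, and the counterexample is given in Section~\ref{sec:7}.

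\section{Mathematical setting and main results}\label{sec:2}

\subsection{Notation}

We write $\M$ for the space of symmetric $n\times n$ matrices, with scalar product $\sigma:\tau=\tr(\sigma\tau)$ and norm $|\cdot|$. We set $\tau_D:=\tau-\frac1n(\tr\tau)\Id$, $[\sigma,\tau]:=\sigma\tau-\tau\sigma$, and $a\odot b:=\frac12(a\otimes b+b\otimes a)$. The canonical basis of $\R^n$ is $(e_i)$, the ball of radius $s$ centered at the origin is $B_s$, and $\omega$ is the area of $\Sph^{n-1}$. The norm of $L^p(\Om)$ is $\|\cdot\|_p$. Repeated indices are summed.

If $K\subset\M$ is closed and convex and contains $0$, its recession cone is
\[
K_\infty:=\{\tau\in\M:\ \lambda\tau\in K\text{ for all }\lambda\geq0\}.
\]
It is a closed convex cone, $K+K_\infty=K$, and $K_\infty$ contains every limit of $\tau_j/|\tau_j|$ with $\tau_j\in K$ and $|\tau_j|\to\infty$.

\subsection{The model}

\subsubsection{The body and the boundary displacement}
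Let $n\geq2$. We assume that
\begin{gather}
\Om\subset\R^n\text{ is a bounded Lipschitz domain},\tag{$A_1$}\label{A1}\\
w\in H^1(0,T;H^1(\Om;\R^n)).\tag{$A_2$}
\end{gather}
The displacement is prescribed on $\partial\Om$ as the trace of $w$.

\subsubsection{The material}
The elasticity tensor $\CC$ and the elasticity set $K$ satisfy
\begin{gather}
\CC:\M\to\M\text{ is linear, symmetric and positive definite},\tag{$A_3$}\label{A3}\\
K\subset\M\text{ is closed and convex, with $0$ in its interior}.\tag{$A_4$}\label{A4}
\end{gather}
We set $\A:=\CC^{-1}$. We call $K$ \emph{isotropic} if $QKQ^T=K$ for all $Q\in SO(n)$.

\subsubsection{The load}
We assume that
\begin{equation}\tag{$A_5$}
f\in L^2(0,T;W^{2,n}_\loc(\Om;\R^n)),
\end{equation}
and we impose the safe load condition: there are $\delta_*>0$ and $\chi\in H^1(0,T;L^2(\Om;\M))$, with $\|\chi\|_\infty,\|\dot\chi\|_\infty\in L^2(0,T)$, such that
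\begin{equation}\tag{$A_6$}\label{A6}
-\Div\chi=f,\qquad \chi+\tau\in K\ \text{ a.e., whenever }|\tau|\leq\delta_*.
\end{equation}
The set of admissible stresses at time $t$ is
\[
\Sigma(t):=\{\tau\in L^2(\Om;\M):\ \tau\in K\text{ a.e.},\ \Div(\tau-\chi(t))=0\}.
\]

\subsubsection{The initial stress}
Finally, we are given
\begin{equation}\tag{$A_7$}\label{A7}
\sigma_0\in\Sigma(0)\cap H^1_\loc(\Om;\M).
\end{equation}

We use the classical stress formulation of \eqref{eq:model} (see \cite{J,Suquet}), which makes sense for every $K$ and in every dimension.

\begin{defn}\label{def:stress}
The \emph{stress of the quasi-static evolution} is a function $\sigma\in AC([0,T];L^2(\Om;\M))$ such that $\sigma(0)=\sigma_0$, $\sigma(t)\in\Sigma(t)$ for all $t$, and
\begin{equation}\label{eq:VI}
\int_0^T\!\!\int_\Om(\A\dot\sigma-E\dot w):(\tau-\sigma)\geq0
\end{equation}
for all $\tau\in L^\infty(0,T;L^2(\Om;\M))$ with $\tau(t)\in\Sigma(t)$ for a.e.\ $t$.
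\end{defn}

This function exists and is unique (Proposition~\ref{prop:conv}). It is the stress in the formulations that involve a displacement in $BD(\Om)$ and a measure valued plastic strain. For pressure independent criteria we refer to \cite[Section~6]{DMDSM}. The stress in \cite{BM} is, by \cite[Proposition~3.3]{BM}, the limit of the same approximations that we use below.

\subsection{The results}

\begin{thm}\label{thm:main}
Assume \eqref{A1}--\eqref{A7} and let $K$ be isotropic. If $n=2$ or $n=3$, then the stress of the quasi-static evolution satisfies
\[
\sigma\in L^\infty(0,T;H^1_\loc(\Om;\M)).
\]
The same is true in every dimension in each of the following cases:
\begin{itemize}
\item[(a)] the set $\{\tau_D:\tau\in K\}$ is bounded;
\item[(b)] $K_\infty$ contains one of the matrices $\pm(\Id+e_1\otimes e_1)$;
\item[(c)] $K=\{\tau\in\M:\ |\tau_D|+\alpha\tr\tau\leq\kappa\}$ for some $\alpha,\kappa>0$.
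\end{itemize}
\end{thm}

Case (a) contains the Tresca criterion and all bounded isotropic sets, and case (b) contains the Rankine criterion. For $n=2$, the hypotheses of \cite[Theorem~2.7]{BM} imply \eqref{A1}--\eqref{A7}.

The next result shows that isotropy cannot be dropped.

\begin{thm}\label{thm:counter}
Let $n\geq2$, assume \eqref{A3} and \eqref{A4}, and set $\sigma^*:=2e_1\odot e_n$. Suppose that $K\subset\{\tau:\tau_{1n}\leq1\}$, and that $K$ contains a neighborhood of $\sigma^*$ in the hyperplane $\{\tau:\tau_{1n}=1\}$. Then there exist a bounded Lipschitz domain $\Om$ containing $0$, a time $T>0$, a smooth function $w$, and $\sigma^\sharp\in\M\setminus\{0\}$ such that the stress corresponding to $f=0$ and $\sigma_0=\sigma^*$ is
\[
\sigma(x,t)=\sigma^*+t\,\mathbf 1_{\{x_n>0\}}\,\sigma^\sharp .
\]
In particular, $\sigma(t)\notin H^1_\loc(\Om;\M)$ for all $t\in(0,T]$.
\end{thm}

An example is $K=\{\tau:|\tau_D|\leq2,\ |\tau_{1n}|\leq1\}$. One can also take $K=K_D+\R\,\Id$ with $K_D$ compact and of class $C^\infty$. Hence the curvature assumption in \cite{BGM} cannot be dropped either.

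\section{The visco-plastic approximation}\label{sec:3}

The material in this section is standard (see \cite{Suquet,BM}), and we include the short proofs. Let $\Pi_K$ be the orthogonal projection onto $K$. For $\e\in(0,1]$ set
\[
G_\e(\tau):=\frac{\dist(\tau,K)^2}{2\e}.
\]
This function is convex, and its gradient $DG_\e(\tau)=(\tau-\Pi_K\tau)/\e$ is $1/\e$-Lipschitz.

\subsection{Existence and energy estimates}

\begin{prop}\label{prop:perzyna}
Assume \eqref{A1}--\eqref{A7}. There exist $\sigma_\e\in H^1(0,T;L^2(\Om;\M))$ and $v_\e\in L^2(0,T;H^1(\Om;\R^n))$ such that $\sigma_\e(0)=\sigma_0$, $v_\e=\dot w$ on $\partial\Om$, and
\begin{equation}\label{eq:perzyna}
-\Div\sigma_\e=f,\qquad Ev_\e=\A\dot\sigma_\e+q_\e,\qquad q_\e:=DG_\e(\sigma_\e).
\end{equation}
Set $N_\e(t):=1+\|\dot\sigma_\e(t)\|_2+\|\dot w(t)\|_{H^1(\Om)}$. There is $C$, independent of $\e$, such that
\begin{equation}\label{eq:en1}
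\sup_{t}\|\sigma_\e(t)\|_2+\|N_\e\|_{L^2(0,T)}\leq C
\end{equation}
and, for a.e.\ $t$,
\begin{multline}\label{eq:en2}
\|q_\e\|_1+\|\sigma_\e:q_\e\|_1+\|G_\e(\sigma_\e)\|_1+\|v_\e\|_{n/(n-1)}\\
+\e\|q_\e\|_2^2+\e\|q_\e\|_2\|v_\e\|_2\leq CN_\e .
\end{multline}
\end{prop}

\begin{proof}
We omit the index $\e$. Let $\Z$ be the space of divergence free fields in $L^2(\Om;\M)$, and let $\mathbb P$ be the orthogonal projection onto $\Z$. By Korn's inequality, $\Z^\perp=\{Ez:z\in H^1_0(\Om;\R^n)\}$. So the problem amounts to finding $\sigma$ with $\sigma(0)=\sigma_0$, $\sigma-\chi\in\Z$, and
\begin{equation}\label{eq:ode}
\int_\Om(\A\dot\sigma+DG(\sigma)-E\dot w):\tau=0\quad\text{for all }\tau\in\Z .
\end{equation}
Since $\mathbb P\A$ is invertible on $\Z$, this is an ordinary differential equation in $\Z$ for $\sigma-\chi$ with a Lipschitz nonlinearity. It therefore has a unique solution.

Set $\pi:=\Pi_K\sigma$. Then
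\begin{equation}\label{eq:normal}
\sigma=\pi+\e q,\qquad q:(\pi-\tau)\geq0\quad\text{for all }\tau\in K .
\end{equation}
By \eqref{A6} it follows that $q:(\sigma-\chi)\geq\delta_*|q|+\e|q|^2$. Taking $\tau=\sigma-\chi$ in \eqref{eq:ode}, we first obtain $\sup_t\|\sigma\|_2\leq C$ by Gronwall's lemma, and then
\[
\delta_*\|q\|_1+\e\|q\|_2^2\leq\int_\Om q:(\sigma-\chi)=\int_\Om(E\dot w-\A\dot\sigma):(\sigma-\chi)\leq CN .
\]
As $\chi$ is bounded and $0\leq G(\sigma)\leq\sigma:q$, this also bounds the second and third terms in \eqref{eq:en2}. Strauss' inequality $\|z\|_{n/(n-1)}\leq C\|Ez\|_1$ for $z\in H^1_0$ (see \cite{St}), applied to $v-\dot w$, bounds the fourth. For the last term we use $\e\|q\|_2\leq\|\sigma\|_2$ and Korn's inequality, which gives $\|v\|_2\leq C(N+\|q\|_2)$.

Finally, take $\tau=\dot\sigma-\dot\chi$ in \eqref{eq:ode}. Since $\int_0^T\!\int_\Om q:\dot\sigma=\int_\Om G(\sigma(T))\geq0$, we get
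\[
\int_0^T\!\!\int_\Om\A\dot\sigma:\dot\sigma\leq\int_0^T\!\!\int_\Om\big((\A\dot\sigma+q):\dot\chi+E\dot w:(\dot\sigma-\dot\chi)\big)\leq C\|N\|_{L^2(0,T)},
\]
and \eqref{eq:en1} follows.
\end{proof}

\subsection{The limit $\e\to0$}

\begin{prop}\label{prop:conv}
There is exactly one function $\sigma$ as in Definition~\ref{def:stress}, and $\sigma_\e\rightharpoonup\sigma$ weakly in $H^1(0,T;L^2(\Om;\M))$.
\end{prop}

\begin{proof}
Let $\sigma$ be a weak limit point of $(\sigma_\e)$, which exists by \eqref{eq:en1}. By \eqref{eq:en2} we have $\dist(\sigma_\e,K)=\e|q_\e|\to0$ in $L^2(\Om\times(0,T))$, so $\sigma(t)\in\Sigma(t)$ for all $t$. If $\tau$ is as in Definition~\ref{def:stress}, then \eqref{eq:ode} and \eqref{eq:normal} give
\[
\int_0^T\!\!\int_\Om(\A\dot\sigma_\e-E\dot w):(\tau-\sigma_\e)=\int_0^T\!\!\int_\Om q_\e:(\sigma_\e-\tau)\geq0 .
\]
We obtain \eqref{eq:VI} by the weak lower semicontinuity of $\int_\Om\A\sigma_\e(T):\sigma_\e(T)$. If $\sigma$ and $\sigma'$ are two solutions, we test each inequality with the other solution on $(0,t)$ and add. This gives $\int_0^t\!\int_\Om\A(\dot\sigma-\dot\sigma'):(\sigma-\sigma')\leq0$, hence $\sigma=\sigma'$.
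\end{proof}

Throughout Sections~\ref{sec:4}--\ref{sec:6}, $K$ is isotropic and \emph{we omit the index $\e$}. Thus $\sigma,v,q,G,N$ refer to the visco-plastic problem, and $\pi=\Pi_K\sigma$.

\section{Some consequences of isotropy}\label{sec:4}

\subsection{A commutator estimate}

At a fixed time, and for $x,y\in\Om$, we consider the convexity defect
\begin{equation}\label{eq:B}
\B(x,y):=G(\sigma(y))-G(\sigma(x))-q(x):(\sigma(y)-\sigma(x)).
\end{equation}
It is the nonlocal substitute for $\partial_k\sigma:\partial_kq$. Since $G$ is convex with $1/\e$-Lipschitz gradient,
\begin{equation}\label{eq:B1}
0\leq\B(x,y)\leq\frac1{2\e}|\sigma(x)-\sigma(y)|^2 .
\end{equation}
From $G(\sigma)=\frac\e2|q|^2$ and $\sigma=\pi+\e q$ we get
\begin{equation}\label{eq:B2}
\B(x,y)=q(x):(\pi(x)-\pi(y))+\frac\e2|q(x)-q(y)|^2 .
\end{equation}
Moreover, the inequality $G(\tau)\geq G(\sigma(x))+q(x):(\tau-\sigma(x))$ shows that
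\begin{equation}\label{eq:B3}
G(\tau)\leq G(\sigma(y))\quad\Longrightarrow\quad q(x):(\tau-\sigma(y))\leq\B(x,y).
\end{equation}

\begin{lem}\label{lem:comm}
For all $x,y\in\Om$,
\begin{gather}
\big|[\sigma(y),q(x)]\big|^2\leq8\,|\sigma_D(y)|\,|q_D(x)|\,\B(x,y),\label{eq:comm}\\
|\sigma_D(x)|\,|q_D(x)|\leq n^2\,\sigma_D(x):q_D(x).\label{eq:order}
\end{gather}
\end{lem}

\begin{proof}
Write $\tau=\sigma(y)$ and $q=q(x)$. Since $G$ is isotropic, \eqref{eq:B3} gives
\begin{equation}\label{eq:rot}
q_D:(Q\tau_DQ^T-\tau_D)\leq\B(x,y)\quad\text{for all }Q\in SO(n).
\end{equation}
To prove \eqref{eq:comm} we may assume that $[\tau,q]\neq0$. The matrix $W:=-[\tau,q]/|[\tau,q]|$ is skew-symmetric. The function $h(a):=q_D:(e^{aW}\tau_De^{-aW})$ satisfies $h'(0)=\tr(W[\tau,q])=|[\tau,q]|$ and $|h''|\leq4|\tau_D||q_D|$. Hence
\[
a\,|[\tau,q]|-2a^2|\tau_D||q_D|\leq\B(x,y)\quad\text{for all }a\in\R,
\]
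and \eqref{eq:comm} follows by maximizing in $a$.

Now let $y=x$, so that $\B(x,y)=0$. Let $\tau_i$ and $q_i$ be the eigenvalues of $\tau$ and $q$ in decreasing order. Choose $Q$ in \eqref{eq:rot} so that it maps an ordered eigenbasis of $\tau$ to one of $q$. Then
\[
\tau_D:q_D\geq\frac1{2n}\sum_{i,j}(\tau_i-\tau_j)(q_i-q_j)\geq\frac1n(\tau_1-\tau_n)(q_1-q_n)\geq\frac1{n^2}|\tau_D||q_D| .\qedhere
\]
\end{proof}

\subsection{Rank-one directions pointing into $K$}

The next lemma is specific to dimension three. We use the following fact.
\begin{itemize}
\item[$(\ast)$] Let $n=3$ and $\tau\in K$. If $\tau'\in\M$ has the same trace as $\tau$, and its spectrum lies between the extreme eigenvalues of $\tau$, then $\tau'\in K$.
\end{itemize}
Indeed, the vector of eigenvalues of $\tau'$ is then majorized by that of $\tau$. It is therefore a convex combination of permutations of the latter (see \cite[Chapter~II]{Bh}).

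\begin{lem}\label{lem:inward}
Let $n=3$, and suppose that condition {\rm(b)} of Theorem~\ref{thm:main} fails. Then there exist $M\geq1$ and $\delta\in(0,1]$ with the following property. For every $\tau\in K$ with $|\tau|>M$ there are $e\in\Sph^2$ and $\varsigma\in\{-1,1\}$ such that
\[
\tau+\varsigma\,\delta\,\xi\otimes\xi\in K\quad\text{for all }\xi\in\Sph^2\text{ with }|\xi-e|\leq\delta .
\]
\end{lem}

\begin{proof}
Fix $r_0\in(0,1]$ such that $\{|\tau|\leq r_0\}\subset K$. The cone $K_\infty$ is isotropic and convex. So if it contains a matrix with eigenvalues $a_1\geq a_2\geq a_3$, it contains $\diag(b,b,a_3)$ with $b=(a_1+a_2)/2$, as well as $(a_1+a_2+a_3)\Id$.

\smallskip
{\bf Step 1.} Suppose that $K_\infty$ contains a nonzero trace free matrix. Then it contains $\diag(1,1,-2)$ and all its rotations, and these positively span the space of trace free matrices. Hence $K=\{\tau:\tr\tau\in J\}$ for an interval $J\supset[-r_0,r_0]$. It suffices to take $\delta=r_0$ and $\varsigma$ such that $\varsigma\tr\tau\leq0$.

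\smallskip
{\bf Step 2.} In the remaining case every nonzero element of $K_\infty$ is definite. Indeed, up to replacing $K$ by $-K$, we may assume that its trace is positive, so that $\Id\in K_\infty$. If $a_3\leq0$, then $K_\infty$ contains $\diag(b,b,a_3)-a_3\Id$, and thus $\diag(1,1,0)$. It then contains $\diag(1,1,0)+\diag(1,0,1)=\Id+e_1\otimes e_1$, which is excluded.

By compactness, there are $M\geq1$ and $\theta\in(0,1/3]$ such that every $\tau\in K$ with $|\tau|>M$ satisfies, up to replacing $(\tau,K)$ by $(-\tau,-K)$,
\[
\Id\in K_\infty,\qquad \tau_1\geq\tau_2\geq\tau_3\geq\theta\tr\tau,\qquad\tr\tau>1 .
\]

\smallskip
{\bf Step 3.} Set $\delta:=\min\{r_0/4,\theta/2\}\leq1/6$. If $|\xi-e|\leq\delta$, then by Weyl's inequality the ordered eigenvalues of $\tau\pm\delta\,\xi\otimes\xi$ and of $\tau\pm\delta\,e\otimes e$ differ by at most $2\delta^2$. We distinguish three cases.

If $\tau_2-\tau_3\geq r_0/4$, let $e$ be an eigenvector for $\tau_3$ and let $\tau':=\tau+\delta\,\xi\otimes\xi$. The spectrum of $\tau'$ lies in $[\tau_3+\delta-2\delta^2,\tau_1+2\delta^2]$. Hence $\tau'-\frac\delta3\Id$ has the same trace as $\tau$, and its spectrum lies in $[\tau_3,\tau_1]$. By $(\ast)$ it belongs to $K$, and so does $\tau'$ because $\Id\in K_\infty$.

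If $\tau_1-\tau_2\geq r_0/4$, let $e$ be an eigenvector for $\tau_1$ and let $\tau':=\tau-\delta\,\xi\otimes\xi$. The spectrum of $\tau'$ lies in $[\tau_3-\theta\delta,\tau_1-(1-\theta)\delta]$. The matrix $(1-\delta/\tr\tau)\tau$ belongs to $K$ and has the same trace as $\tau'$. Its smallest eigenvalue is at most $\tau_3-\theta\delta$, and its largest is at least $\tau_1-(1-2\theta)\delta$. Hence $\tau'\in K$ by $(\ast)$.

If both gaps are smaller than $r_0/4$, then $|\tau+\delta\,\xi\otimes\xi-\tau_3\Id|\leq r_0$ for every $\xi$, and $\tau_3\Id\in K_\infty$. Hence $\tau+\delta\,\xi\otimes\xi\in K$.
\end{proof}

\section{A nonlocal estimate for the stress}\label{sec:5}

Fix a ball $B_{3R}\subset\subset\Om$ with $R\leq1$, centered at the origin after a translation. From now on we add $\|f(t)\|_{W^{2,n}(B_{3R})}$ to $N(t)$. Then \eqref{eq:en1} and \eqref{eq:en2} still hold, and $\|f(t)\|_{L^\infty(B_{3R})}\leq CN(t)$.

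The letters $r,s,d$ denote radii. Constants $C$ may depend on $R$ and on the data, but not on $\e,t,r,s,d$. We write $C_d$ for a quantity of the form $Cd^{-m}$, where $m\geq0$ depends only on $n$.

\subsection{The kernels}

For $r>0$ and $h\in\R^n$ let
\[
\rho_r(h):=\frac{|h|^{1-n}}{\omega r}\,\mathbf 1_{B_r}(h),\qquad
\gamma_r(h):=\frac1\omega\int_{|h|}^\infty\Big(1-\frac ar\Big)_+a^{1-n}\,da .
\]
A direct computation gives $\int\rho_r=1$ and
\begin{equation}\label{eq:kernel}
-\Delta\gamma_r=\delta_0-\rho_r,\qquad|\nabla\gamma_r|\leq r\rho_r,\qquad0\leq\gamma_r\leq r^2\rho_r,\qquad\int\gamma_r=\frac{r^2}{6n},
\end{equation}
where $\delta_0$ is the Dirac mass. In convolutions, functions are extended by zero. The two quantities to be estimated are
\[
Y(s):=\sup_{t\in[0,T]}\|\sigma(t)\|_{H^1(B_s)},\qquad
Z(s,r):=\int_0^T\!\!\int_{B_s}\!\int\rho_r(x-y)\,\B(x,y)\,dy\,dx\,dt .
\]

\subsection{The estimate}

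Let $s\geq R$ and $d>0$ satisfy $s+2d\leq3R$. Choose $\eta\in C^\infty_c(B_{s+d};[0,1])$ with $\eta=1$ on $B_s$ and $\|\eta\|_{C^3}\leq C_d$, and set $\varphi:=\eta^2$. Define
\[
I_1:=\int|\nabla\eta|^2\tr\sigma\,\tr q,\qquad I_2:=\int(\sigma:D^2\varphi)\tr q,\qquad I_3:=\int\sigma_{ij}v_k\,\partial_{ijk}\varphi .
\]
For fixed $\e$, these functions of time are integrable.

\begin{prop}\label{prop:key}
We have
\begin{equation}\label{eq:Y}
Y(s)^2\leq C_d\Big(1+\int_0^T\big(|I_1|+|I_2|+|I_3|\big)\,dt\Big)<+\infty,
\end{equation}
and, for $0<r\leq d$,
\begin{equation}\label{eq:Z}
Z(s,r)\leq C_d\,r^2\Big(1+\int_0^T\!\!\int_{B_{s+d}}(|q|+|v|)\,(\rho_r*|\sigma|)\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $0<r\leq d$, and set $S:=\gamma_r*\sigma$ and $F:=\gamma_r*f$. Then $S\in H^2$ and $-\Delta S=\sigma-\rho_r*\sigma$. In $B_{s+d}$ we have $-\Div S=F$ and $\|F\|_{W^{2,n}}+\|F\|_{L^\infty}\leq Cr^2N$. In double integrals $\rho$ stands for $\rho_r(x-y)$. We define
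\begin{align*}
\E(t)&:=\frac14\iint\rho\,\varphi(x)\,\A(\sigma(x)-\sigma(y)):(\sigma(x)-\sigma(y))\,dx\,dy,\\
\D(t)&:=\iint\rho\,\varphi(x)\,\B(x,y)\,dx\,dy .
\end{align*}
Since $\nabla\gamma_r$ has zero mean,
\begin{equation}\label{eq:gradS}
\partial_kS(x)=\int\partial_k\gamma_r(x-y)\,(\sigma(y)-\sigma(x))\,dy,\qquad\text{hence}\quad\|\eta\nabla S\|_2\leq Cr\,\E^{1/2}.
\end{equation}

\smallskip
{\bf Step 1.} We derive the analogue of \eqref{eq:formal}. Integrating by parts twice,
\begin{align*}
-\int\varphi\,\Delta S:Ev&=\int\Delta S_{ij}\,v_j\,\partial_i\varphi-\int\varphi\,\Delta F\cdot v\\
&=-\int\partial_kS_{ij}\,\partial_kv_j\,\partial_i\varphi-\int\partial_kS_{ij}\,v_j\,\partial_{ik}\varphi-\int\varphi\,\Delta F\cdot v .
\end{align*}
In the first integral of the last line we write $\partial_kv_j=2(Ev)_{jk}-\partial_jv_k$, and we use
\[
\int\partial_kS_{ij}\,\partial_jv_k\,\partial_i\varphi=\int v_k\,\partial_kF_i\,\partial_i\varphi+\int(S:D^2\varphi)\Div v+\int S_{ij}v_k\,\partial_{ijk}\varphi .
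\]
For the second one, an integration by parts in $x_i$ gives
\[
-\int\partial_kS_{ij}\,v_j\,\partial_{ik}\varphi=\int\partial_k\varphi\,\partial_kS:Ev-\int\partial_k\varphi\,\partial_kF\cdot v .
\]
By \eqref{eq:en2}, the terms containing $F$ are bounded by $C_dr^2N^2$. Therefore
\begin{multline}\label{eq:identity}
\int\varphi\,(\sigma-\rho_r*\sigma):Ev\leq\int\partial_k\varphi\,\partial_kS:Ev-2\int\partial_i\varphi\,(\partial_kS\,Ev)_{ik}\\
+\int(S:D^2\varphi)\Div v+\int S_{ij}v_k\,\partial_{ijk}\varphi+C_dr^2N^2 .
\end{multline}
We now substitute $Ev=\A\dot\sigma+q$ on both sides.

\smallskip
{\bf Step 2.} Consider the left hand side of \eqref{eq:identity}. Exchanging $x$ and $y$, we find
\[
\int\varphi\,\A\dot\sigma:(\sigma-\rho_r*\sigma)=\dot\E+\frac12\iint\rho\,(\varphi(x)-\varphi(y))\,\A\dot\sigma(x):(\sigma(x)-\sigma(y)).
\]
For $|x-y|\leq r$ we have $|\varphi(x)-\varphi(y)|\leq C_dr(\eta(x)+\eta(y))$, so the last term is bounded in absolute value by $C_drN\E^{1/2}$. Next, by \eqref{eq:B},
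\[
\int\varphi\,q:(\sigma-\rho_r*\sigma)=\D+\int(\varphi-\rho_r*\varphi)\,G(\sigma),
\]
and $|\varphi-\rho_r*\varphi|\leq C_dr^2$ because $\rho_r$ is even. Thus the left hand side of \eqref{eq:identity} is at least
\[
\dot\E+\D-C_d\big(rN\E^{1/2}+r^2N\big).
\]

\smallskip
{\bf Step 3.} Consider the right hand side of \eqref{eq:identity}. By \eqref{eq:gradS} and $\|S\|_2\leq Cr^2$, the terms containing $\dot\sigma$ are bounded by $C_d(rN\E^{1/2}+r^2N)$. It remains to estimate the first two integrals with $q$ in place of $Ev$.

For the first one, \eqref{eq:gradS} and \eqref{eq:B} give
\[
\partial_kS(x):q(x)=\partial_k\big(\gamma_r*G(\sigma)\big)(x)-\int\partial_k\gamma_r(x-y)\,\B(x,y)\,dy .
\]
We integrate by parts in the term containing $G$, and use $2r\eta|\nabla\eta|\leq\frac14\varphi+4r^2|\nabla\eta|^2$ in the other one. This yields
\[
\int\partial_k\varphi\,\partial_kS:q\leq C_dr^2N+\frac14\D+4r^2\iint\rho\,|\nabla\eta(x)|^2\,\B(x,y).
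\]

For the second one we use the equilibrium equation, which gives
\[
(\partial_kS\,q)_{ik}=[\partial_kS,q]_{ik}+q_{ij}\,\partial_kS_{jk}=[\partial_kS,q]_{ik}-(qF)_i .
\]
By \eqref{eq:comm} and \eqref{eq:kernel},
\[
\big|[\partial_kS(x),q(x)]\big|\leq r\int\rho_r(x-y)\big(8\,|\sigma_D(y)|\,|q_D(x)|\,\B(x,y)\big)^{1/2}dy .
\]
Hence, by Young's inequality,
\[
2\Big|\int\partial_i\varphi\,(\partial_kS\,q)_{ik}\Big|\leq C_dr^2N^2+\frac14\D+Cr^2\int|\nabla\eta|^2\,|q_D|\,(\rho_r*|\sigma_D|).
\]

\smallskip
{\bf Step 4.} Collecting these estimates, we obtain
\[
\dot\E+\frac12\D\leq C_d\big(rN\E^{1/2}+r^2N^2\big)+Cr^2\,\mathcal R_r,
\]
where
\begin{multline*}
\mathcal R_r:=\int|\nabla\eta|^2\,|q_D|\,(\rho_r*|\sigma_D|)+\iint\rho\,|\nabla\eta(x)|^2\,\B(x,y)\\
+r^{-2}\Big|\int(S:D^2\varphi)\tr q\Big|+r^{-2}\Big|\int S_{ij}v_k\,\partial_{ijk}\varphi\Big| .
\end{multline*}
By \eqref{A7}, $\E(0)\leq Cr^2$. We integrate in time and use \eqref{eq:en1} and Young's inequality to get
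\begin{equation}\label{eq:ED}
\sup_t\E+\int_0^T\D\,dt\leq C_d\,r^2\Big(1+\int_0^T\mathcal R_r\,dt\Big).
\end{equation}
Since $|S|\leq r^2\rho_r*|\sigma|$ and $\B(x,y)\leq G(\sigma(y))+\sigma(x):q(x)+|q(x)||\sigma(y)|$, this implies \eqref{eq:Z}.

To prove \eqref{eq:Y} we let $r\to0$ with $\e$ fixed. In $L^2(\Om\times(0,T))$ we have $6nr^{-2}S\to\sigma$ and $\rho_r*|\sigma_D|\to|\sigma_D|$. The time integral of the second term in $\mathcal R_r$ tends to zero by \eqref{eq:B1}. Moreover, \eqref{eq:order} gives $|\sigma_D||q_D|\leq n^2\sigma:q-n\tr\sigma\tr q$. Hence, by \eqref{eq:en2},
\[
\limsup_{r\to0}\int_0^T\mathcal R_r\,dt\leq C_d+C\int_0^T\big(|I_1|+|I_2|+|I_3|\big)\,dt .
\]
For every $t$ we have $6nr^{-2}S(t)\to\sigma(t)$ in $L^2$, and $\|\nabla(r^{-2}S(t))\|^2_{L^2(B_s)}\leq Cr^{-2}\E(t)$ by \eqref{eq:gradS}. So \eqref{eq:Y} follows from \eqref{eq:ED}.
\end{proof}

\section{A uniform Sobolev bound for the stress}\label{sec:6}

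\begin{prop}\label{prop:unif}
Under the assumptions of Theorem~\ref{thm:main}, $Y(R)\leq C$ with $C$ independent of $\e$.
\end{prop}

The proof occupies this section. We use the following iteration lemma (see \cite[Lemma~6.1]{Gi}). Let $X:[a,b]\to[0,\infty)$ be bounded, let $\theta<1$, and assume that
\begin{equation}\label{eq:iter}
X(s)\leq\theta X(s')+C(s'-s)^{-m}\quad\text{for all }a\leq s<s'\leq b .
\end{equation}
Then $X(a)$ is bounded by a constant depending only on $\theta$, $C$, $m$ and $b-a$.

We also need a pointwise bound, modelled on the local boundedness of monotone maps.

\begin{lem}\label{lem:point}
Let $z\in H^1(\Om;\R^n)$ and $\delta\in(0,1]$. The following holds for a.e.\ $y$ with $B_d(y)\subset\Om$. If $e\in\Sph^{n-1}$, $\varsigma\in\{-1,1\}$, and a measurable function $b\geq0$ satisfy
\[
\varsigma\,Ez(x)\xi\cdot\xi\leq b(x)\quad\text{for all }x\in B_d(y)\text{ and all }\xi\in\Sph^{n-1}\text{ with }|\xi-e|\leq\delta,
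\]
then
\[
|z(y)|\leq C(n,\delta)\Big(d^{-n}\|z\|_1+\int_{B_d(y)}\frac{b(x)}{|x-y|^{n-1}}\,dx\Big).
\]
\end{lem}

\begin{proof}
By Fubini's theorem, for a.e.\ $y$ we have
\[
(z(y+\ell\xi)-z(y))\cdot\xi=\int_0^\ell Ez(y+a\xi)\xi\cdot\xi\,da\quad\text{for a.e.\ }(\xi,\ell)\in\Sph^{n-1}\times(-d,d).
\]
Using this identity with $\ell$ and with $-\ell$, we bound $\varsigma z(y)\cdot\xi$ from below and from above. For $|\xi-e|\leq\delta$ we get
\[
|z(y)\cdot\xi|\leq|z(y+\ell\xi)|+|z(y-\ell\xi)|+\int_{-d}^db(y+a\xi)\,da .
\]
It remains to average over these $\xi$ and over $\ell\in(d/2,d)$.
\end{proof}

\subsection{Bounded deviatoric stresses}\label{sec:a}

Assume (a), and take $s=d=R$. By \eqref{eq:normal}, $|\sigma_D|\leq C+\e|q|$. Since $\tr\sigma\tr q=n(\sigma:q-\sigma_D:q_D)$, estimate \eqref{eq:en2} gives $|I_1|+|I_2|\leq CN$.

To bound $I_3$, let $g:=v\cdot\nabla\Delta\varphi$ and let $\bar g$ be its mean over $B_{3R}$. Bogovski\u\i's operator (see \cite[Section~III.3]{Ga}) provides $z\in H^1_0(B_{3R};\R^n)$ with $\Div z=g-\bar g$ and $\|\nabla z\|_p\leq C\|v\|_p$ for both $p=2$ and $p=n/(n-1)$. By the equilibrium equation,
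\[
\frac1n\int\tr\sigma\,\Div z=\int f\cdot z-\int\sigma_D:Ez .
\]
Therefore
\[
I_3=\int(\sigma_D)_{ij}v_k\,\partial_{ijk}\varphi+\frac{\bar g}n\int_{B_{3R}}\tr\sigma+\int f\cdot z-\int\sigma_D:Ez,
\]
and $|I_3|\leq CN\|v\|_{n/(n-1)}+C\e\|q\|_2\|v\|_2\leq CN^2$. Now \eqref{eq:Y} gives $Y(R)\leq C$.

\subsection{Reduction to an estimate for the velocity}

For a fixed $M\geq1$, independent of $\e$, set
\[
U(s):=\int_0^T\|v(t)\|_{L^2(B_s\cap\{|\pi(t)|>M\})}\,dt .
\]

\begin{lem}\label{lem:reduce}
If $R\leq s<s+d\leq2R$, then
\begin{equation}\label{eq:YU}
Y(s)^2\leq C_d\big(1+U(s+d)\,Y(s+d)\big).
\end{equation}
\end{lem}

\begin{proof}
By Proposition~\ref{prop:key}, $Y(2R)$ is finite. Write $\sigma=\e q+\pi'+\pi''$, where $\pi'$ is the projection of $\pi$ onto the ball $\{|\tau|\leq M\}$. The field $\pi''=\pi-\pi'$ is a $1$-Lipschitz function of $\sigma$ that vanishes at $0$. So $|\pi''|\leq|\sigma|$ and $|\nabla\pi''|\leq|\nabla\sigma|$, and both $\pi''$ and $\nabla\pi''$ vanish a.e.\ in $\{|\pi|\leq M\}$.

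The integrals $I_1$ and $I_2$ have the form $\int(\sigma:\Psi)\tr q$, with $\Psi$ supported in $B_{s+d}$ and $\|\Psi\|_{C^1}\leq C_d$. By \eqref{eq:en2}, the part $\e q+\pi'$ of $\sigma$ contributes at most $C_dN$ to each of $I_1,I_2,I_3$. For the remaining part we write
\[
\int(\pi'':\Psi)\tr q=-\int v\cdot\nabla(\pi'':\Psi)-\int(\pi'':\Psi)\tr(\A\dot\sigma).
\]
Hence
\[
|I_1|+|I_2|+|I_3|\leq C_d\big(N+\|v\|_{L^2(B_{s+d}\cap\{|\pi|>M\})}\|\sigma\|_{H^1(B_{s+d})}\big),
\]
and we conclude by \eqref{eq:Y}.
\end{proof}

\subsection{Square integrable velocities}\label{sec:b}

\begin{lem}\label{lem:L2}
If $n=2$, or if {\rm(b)} holds, then $\|v\|_{L^2(B_{2R})}\leq CN$.
\end{lem}

\begin{proof}
For $n=2$ this is part of \eqref{eq:en2}. Let $n\geq3$ and $\beta:=1-2/n$.

\smallskip
{\bf Step 1.} We claim that every $z\in H^1(\R^n;\R^n)$ with compact support satisfies
\begin{equation}\label{eq:strauss}
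\|z\|_{L^2}^{1+\beta}\leq C\int|z|^\beta|Ez| .
\end{equation}
We adapt the argument of \cite{St}. Choose $2n-1$ unit vectors $\xi_j$, any $n$ of which are linearly independent. There is $c>0$ such that, for every $a\in\R^n$, we have $|a\cdot\xi_j|\geq c|a|$ for at least $n$ indices $j$. Integrating along lines,
\[
|z(x)\cdot\xi_j|^{1+\beta}\leq(1+\beta)\int_\R\big(|z|^\beta|Ez|\big)(x+\ell\xi_j)\,d\ell=:g_j(x).
\]
As $(1+\beta)n/(n-1)=2$, it follows that $|z|^2\leq C\sum_J\prod_{j\in J}g_j^{1/(n-1)}$, where $J$ runs over the sets of $n$ indices. Since $g_j$ is constant in the direction $\xi_j$, Gagliardo's inequality gives
\[
\int\prod_{j\in J}g_j^{1/(n-1)}\leq C\prod_{j\in J}\|g_j\|_{L^1(\xi_j^\perp)}^{1/(n-1)}\leq C\Big(\int|z|^\beta|Ez|\Big)^{n/(n-1)},
\]
which proves \eqref{eq:strauss}.

\smallskip
{\bf Step 2.} By \eqref{eq:normal}, $q:\tau\leq0$ for all $\tau\in K_\infty$. By (b) and isotropy, up to changing the signs of $v$, $q$ and $\dot\sigma$, we have $\tr q+q\xi\cdot\xi\geq0$ for all $\xi\in\Sph^{n-1}$. This implies $|q|\leq C\tr q$, and so
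\begin{equation}\label{eq:cone}
\tr q+\beta\,q\xi\cdot\xi\geq(1-\beta)\tr q\geq|q|/C\quad\text{for all }\xi\in\Sph^{n-1}.
\end{equation}
Let $\zeta\in C^\infty_c(B_{3R};[0,1])$ be equal to $1$ on $B_{2R}$, and let $z:=\zeta^{n/2}v$. Then $Ez=\zeta^{n/2}q+k$, with
\[
|k|\leq C\big(|\dot\sigma|+\zeta^{n/2-1}|v|\big)=C\big(|\dot\sigma|+|z|^\beta|v|^{1-\beta}\big).
\]
The divergence of $|z|^\beta z$ involves only the symmetric gradient of $z$. Indeed,
\[
0=\int\Div(|z|^\beta z)=\int_{\{z\neq0\}}|z|^\beta\Big(\tr Ez+\beta\,Ez\frac z{|z|}\cdot\frac z{|z|}\Big).
\]
Together with \eqref{eq:cone}, this gives $\int|z|^\beta|Ez|\leq C\int|z|^\beta|k|$. By \eqref{eq:strauss} and H\"older's inequality,
\[
\|z\|_2^{1+\beta}\leq C\big(\|z\|_2^\beta N+\|z\|_2^{2\beta}N^{1-\beta}\big).
\]
Since $\beta<1$, we conclude that $\|z\|_2\leq CN$.
\end{proof}

If $n=2$ or (b) holds, we thus have $U(2R)\leq C$ with $M=1$. Then \eqref{eq:YU} and Young's inequality give $Y(s)\leq\frac12Y(s+d)+C_d$. This is \eqref{eq:iter} on $[R,2R]$, so $Y(R)\leq C$.

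\subsection{Dimension three}\label{sec:n3}

Let $n=3$. We may assume that (b) fails, and we take $M$ and $\delta$ from Lemma~\ref{lem:inward}. We claim that
\begin{equation}\label{eq:U}
U(s)\leq C_d\big(1+Y(s+3d)\big)^{1/2}\quad\text{whenever }R\leq s<s+3d\leq2R .
\end{equation}

\smallskip
{\bf Step 1.} Let $r\leq d$. We have $\|\rho_r\|_{L^{6/5}}=Cr^{-1/2}$, and $H^1$ embeds into $L^6$. Hence $\rho_r*|\sigma|\leq Cr^{-1/2}Y(s+3d)$ in $B_{s+2d}$. By \eqref{eq:Z} and \eqref{eq:en2},
\begin{equation}\label{eq:Z3}
Z(s+d,r)\leq C_d\,r^{3/2}\big(1+Y(s+3d)\big).
\end{equation}

\smallskip
{\bf Step 2.} Fix a time and a point $y\in B_s$ with $|\pi(y)|>M$. Let $e$ and $\varsigma$ be given by Lemma~\ref{lem:inward} for $\tau=\pi(y)$. If $|\xi-e|\leq\delta$, then $\pi(y)+\varsigma\delta\,\xi\otimes\xi\in K$, and therefore
\[
G(\sigma(y)+\varsigma\delta\,\xi\otimes\xi)\leq G(\sigma(y)).
\]
By \eqref{eq:B3}, $\varsigma\delta\,q(x)\xi\cdot\xi\leq\B(x,y)$ for all $x$. Hence
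\[
\varsigma\,Ev(x)\xi\cdot\xi\leq C|\dot\sigma(x)|+\delta^{-1}\min\{|q(x)|,\B(x,y)\}.
\]
By Lemma~\ref{lem:point}, for a.e.\ such $y$,
\begin{equation}\label{eq:vpoint}
|v(y)|\leq C_dN+C\,(\rho_d*|\dot\sigma|)(y)+C\sum_{j\geq0}J_{2^{-j}d}(y),
\end{equation}
where
\[
J_r(y):=\int_{\{r/2\leq|x-y|<r\}}\frac{\min\{|q(x)|,\B(x,y)\}}{|x-y|^2}\,dx .
\]

\smallskip
{\bf Step 3.} The two entries of the minimum give, respectively,
\[
\|J_r\|_{L^\infty(B_s)}\leq Cr^{-2}N,\qquad\int_0^T\|J_r\|_{L^1(B_s)}\,dt\leq Cr\,Z(s+d,r).
\]
By interpolation, the Cauchy-Schwarz inequality in time, and \eqref{eq:Z3},
\[
\int_0^T\|J_r\|_{L^2(B_s)}\,dt\leq Cr^{-1/2}Z(s+d,r)^{1/2}\leq C_d\,r^{1/4}\big(1+Y(s+3d)\big)^{1/2}.
\]
This is summable over $r=2^{-j}d$. As $\|\rho_d*|\dot\sigma|\|_2\leq N$, estimate \eqref{eq:U} follows from \eqref{eq:vpoint}.

\smallskip
Inserting \eqref{eq:U} into \eqref{eq:YU}, we get
\[
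Y(s)^2\leq C_d\big(1+Y(s+4d)\big)^{3/2}\quad\text{whenever }R\leq s<s+4d\leq2R .
\]
By Young's inequality, $Y(s)\leq\frac12Y(s+4d)+C_d$, and the iteration lemma gives $Y(R)\leq C$.

\subsection{The Drucker-Prager cone in arbitrary dimension}\label{sec:c}

Assume (c). If $\alpha\geq1/\sqrt{n(n-1)}$, then
\[
|(\Id+e_1\otimes e_1)_D|=\sqrt{(n-1)/n}\leq\alpha(n-1)\leq\alpha\tr(\Id+e_1\otimes e_1).
\]
So $-(\Id+e_1\otimes e_1)\in K_\infty$, and we are in case (b). From now on $\alpha<1/\sqrt{n(n-1)}$. Set
\[
A:=\frac\kappa{n\alpha}\Id-\pi,\qquad P:=\tr A,\qquad\mu:=\tr q .
\]
The constraint $\pi\in K$ means that $A$ lies in the cone $\{A':|A'_D|\leq\alpha\tr A'\}$. By \eqref{eq:normal}, $q:A=0$ and $q:A'\geq0$ for all $A'$ in this cone. Therefore
\[
A=P\Big(\frac1n\Id+\alpha a\Big),\qquad q=\frac\mu n\Big(\Id-\frac1\alpha b\Big),\qquad P,\mu\geq0,
\]
where $a$ and $b$ are trace free fields with $|a|,|b|\leq1$. In particular, $|q|\leq C\mu$, $|\sigma|\leq C(1+P+\e|q|)$ and $\|P\|_2\leq C$. For $R\leq s\leq2R$ define
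\[
L(s,r):=\int_0^T\!\!\int_{B_s}\mu\,(\rho_r*P),\qquad\Lambda(s):=\sup_{0<r\leq R}L(s,r).
\]
For fixed $\e$, $\Lambda$ is bounded, since $\mu$ and $P$ are square integrable. Let $R\leq s<s+2d\leq2R$ and $0<r\leq d$.

\smallskip
{\bf Step 1.} We first show that $\Lambda$ controls $Y$ and $Z$. Lemma~\ref{lem:point}, with $|Ev|$ as upper bound, gives
\[
|v|\leq C_dN+C\rho_d*(\mu+|\dot\sigma|)\quad\text{in }B_{s+d}.
\]
The average of $|\cdot|^{1-n}$ over any ball centered at $h$ is at most $C|h|^{1-n}$, and $\rho_r$ is radially decreasing. Hence $\rho_d*\rho_r\leq C\rho_{2d}$. Together with \eqref{eq:en2}, this yields
\[
\int_0^T\!\!\int_{B_{s+d}}(|q|+|v|)\,(\rho_r*|\sigma|)\leq C_d\big(1+\Lambda(s+2d)\big).
\]
Letting $r\to0$, we get the same bound with $|\sigma|$ in place of $\rho_r*|\sigma|$. By Proposition~\ref{prop:key},
\begin{equation}\label{eq:YZL}
Y(s)^2+r^{-2}Z(s,r)\leq C_d\big(1+\Lambda(s+2d)\big).
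\end{equation}

\smallskip
{\bf Step 2.} We next compare $L(s,r)$ with $L(s,r/2)$. Set $\Theta:=\frac1n\Id+\alpha b$. The eigenvalues of $b$ are at least $-\sqrt{(n-1)/n}$, so $\Theta$ is uniformly positive definite by our assumption on $\alpha$. (The invertibility of such a matrix is also the key point in \cite{Se,BM}.) By \eqref{eq:B2},
\begin{align*}
\B(x,y)&=\frac1n\,\mu(x)P(y)\big(1-a(y):b(x)\big)+\frac\e2|q(x)-q(y)|^2\\
&\geq\frac1{2n}\,\mu(x)P(y)\,|a(y)-b(x)|^2+\frac\e2|q(x)-q(y)|^2 .
\end{align*}
We write
\[
\sigma(y)=\frac\kappa{n\alpha}\Id+\e q(x)-P(y)\Theta(x)+X(x,y),
\]
where $X(x,y):=\alpha P(y)(b(x)-a(y))+\e(q(y)-q(x))$. The previous inequality gives
\begin{equation}\label{eq:X}
\mu(x)|X(x,y)|\leq C\big(\mu(x)P(y)+\e\mu(x)^2\big)^{1/2}\,\B(x,y)^{1/2}.
\end{equation}

The function $\phi:=\gamma_r-\gamma_{r/2}$ belongs to $W^{2,1}(\R^n)$, and
\[
\Delta\phi=\rho_r-\rho_{r/2},\qquad|D^2\phi|\leq C\rho_r,\qquad|\nabla\phi|\leq r\rho_r .
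\]
By the equilibrium equation, $\partial_{jk}\phi*\sigma_{ij}=-\partial_k\phi*f_i$ a.e.\ in $B_s$. We insert the above decomposition of $\sigma(y)$, whose first two terms do not depend on $y$ and thus give no contribution. Multiplying by $(\Theta(x)^{-1})_{ki}$ and summing over $i$ and $k$, we obtain
\[
\big|(\rho_r-\rho_{r/2})*P\big|(x)\leq C\int\rho_r(x-y)\,|X(x,y)|\,dy+CrN .
\]
We multiply by $\mu(x)$, integrate, and use \eqref{eq:X}, \eqref{eq:en2} and \eqref{eq:YZL}. This gives
\begin{equation}\label{eq:tel}
\begin{split}
|L(s,r)-L(s,r/2)|&\leq C\big(1+\Lambda(s)\big)^{1/2}Z(s,r)^{1/2}+Cr\\
&\leq C_d\,r\,\big(1+\Lambda(s+2d)\big).
\end{split}
\end{equation}

\smallskip
{\bf Step 3.} For every $r'\in(0,R]$ we have $\rho_{r'}\leq\frac12\rho_{r'/2}+C(r')^{-n}\mathbf 1_{B_{r'}}$, so that
\[
L(s,r')\leq\frac12\Lambda(s)+C(r')^{-n}.
\]
Fix $r_0\in(0,d]$. We use this bound for $r'\geq r_0/2$, and we reach smaller radii by summing \eqref{eq:tel} over dyadic scales. We obtain
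\[
\Lambda(s)\leq\frac12\Lambda(s)+Cr_0^{-n}+C_d\,r_0\,\big(1+\Lambda(s+2d)\big).
\]
With $r_0:=\min\{d,1/(4C_d)\}$ this implies $\Lambda(s)\leq\frac34\Lambda(s+2d)+C_d$. The iteration lemma on $[3R/2,2R]$ gives $\Lambda(3R/2)\leq C$. Then \eqref{eq:YZL}, with $s=R$ and $d=R/4$, gives $Y(R)\leq C$.

\medskip
Subsections~\ref{sec:a}, \ref{sec:b}, \ref{sec:n3} and \ref{sec:c} cover all the cases, so Proposition~\ref{prop:unif} is proved.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Om'\subset\subset\Om$. We cover $\overline{\Om'}$ by finitely many balls to which Proposition~\ref{prop:unif} applies, and obtain $\|\sigma_\e(t)\|_{H^1(\Om')}\leq C$ for all $t$ and $\e$. By Proposition~\ref{prop:conv}, $\sigma_\e(t)$ converges weakly in $L^2$, for every $t$, to the stress of the quasi-static evolution at time $t$. The bound passes to the limit.
\end{proof}

\section{A discontinuous stress for an anisotropic yield criterion}\label{sec:7}

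In the following example, the upper part of a T-shaped body is stretched while it slides over the lower part.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The linear map $b\mapsto\CC(b\odot e_n)e_n$ is positive definite on $\R^n$. Hence there is $b\in\R^n$ such that
\[
\sigma^\sharp:=\CC(e_1\otimes e_1+b\odot e_n)\quad\text{satisfies}\quad\sigma^\sharp e_n=0 .
\]
Clearly $\sigma^\sharp\neq0$. Since $\sigma^\sharp_{1n}=0$, there is $T>0$ such that $\sigma^*+t\sigma^\sharp\in K$ for all $t\in[0,T]$. Let
\[
\Om:=\big((-2,2)^{n-1}\times(-1,0)\big)\cup(-1,1)^n,\qquad\ell(x):=(x_1+2)e_1+x_nb,
\]
so that $E\ell=\A\sigma^\sharp$. Choose a nonnegative $\zeta\in C^\infty_c((-2,2)^{n-1}\times(-1,2))$ equal to $1$ on $[-1,1]^{n-1}\times[0,1]$, and set $w(x,t):=t\,\zeta(x)\ell(x)$. With $f=0$, $\chi=0$ and $\sigma_0=\sigma^*$, assumptions \eqref{A1}--\eqref{A7} hold.

Let $\sigma(t):=\sigma^*+t\,\mathbf 1_{\{x_n>0\}}\sigma^\sharp$. This field takes values in $K$, and it is divergence free because $\sigma^\sharp e_n=0$. So $\sigma(t)\in\Sigma(t)$, and it remains to check \eqref{eq:VI}.

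Let $\tau\in\Sigma(t)$ and $h_k(x_n):=\min\{1,(1+kx_n)_+\}$. The function $(1-h_k)\zeta\ell$ belongs to $H^1_0(\Om;\R^n)$, and therefore
\[
\int_\Om(\tau-\sigma):E\dot w=\int_\Om(\tau-\sigma):E(h_k\zeta\ell).
\]
We have
\[
E(h_k\zeta\ell)=h_kE(\zeta\ell)+x_nh_k'\,\zeta\;b\odot e_n+h_k'\,\zeta\,(x_1+2)\;e_1\odot e_n .
\]
As $k\to\infty$, the first term converges in $L^2(\Om;\M)$ to $\mathbf 1_{\{x_n>0\}}E\ell=\A\dot\sigma$, and the second one converges to zero. The scalar product of the third term with $\tau-\sigma$ equals $h_k'\zeta(x_1+2)(\tau_{1n}-1)$, which is nonpositive. Hence
\[
\int_\Om(\tau-\sigma):E\dot w\leq\int_\Om(\tau-\sigma):\A\dot\sigma .
\]
This proves \eqref{eq:VI}, and by uniqueness $\sigma$ is the stress of the evolution.
\end{proof}

\end{document}
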